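\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\bz}{\mathbb Z}
\newcommand{\br}{\mathbb R}
\newcommand{\bbf}{\mathbb F}
\newcommand{\bh}{\mathbb H}
\newcommand{\rt}{\widetilde{\mathbb R}}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\sss}{S^2\!\times\!S^2}
\newcommand{\cp}{\mathbb C\mathrm P^2}
\newcommand{\cpb}{\overline{\mathbb C\mathrm P}{}^2}
\newcommand{\swf}{\mathrm{SWF}}
\newcommand{\hf}{\widehat{\mathit{HF}}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ck}{\mathcal K}
\newcommand{\wb}{\overline w}

\title{Unbounded stable isotopy in four dimensions}
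\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n$ we construct two homologous $2$-spheres with simply-connected complements, in a compact simply-connected $4$-manifold with boundary, that are topologically isotopic but are not smoothly isotopic after $n$ stabilizations by $\sss$. There are similar examples in every genus. The spheres are characteristic, as they must be, since one stabilization is known to suffice in every other homology class. They arise from pairs of spin manifolds that survive $n$ stabilizations and yet become diffeomorphic after summing with a single $\cp$.
\end{abstract}

\maketitle

\section{Introduction}

Smooth phenomena in dimension four tend to disappear under \emph{stabilization}, that is, connected sum with $\sss$. Wall \cite{W1} proved this for homotopy equivalent closed simply-connected manifolds. There is a parallel theorem for surfaces: in a compact simply-connected $4$-manifold, topologically isotopic smooth surfaces become smoothly isotopic after enough stabilizations \cite{Ga,GOP}. Neither theorem says how many are needed.

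Auckly, Kim, Melvin and Ruberman \cite{AKMR} asked for bounds in the basic case of homologous spheres with simply-connected complements, and built infinite families for which the number is one. With Schwartz \cite{AKMRS} they later proved that one is always enough for surfaces with simply-connected complements, in any genus, if the homology class is \emph{ordinary}, meaning not dual to $w_2$. In the remaining \emph{characteristic} case their theorem requires the twisted bundle $S^2\widetilde\times S^2$ instead. Hayden, Kang and Mukherjee \cite{HKM}, using a cork of Kang \cite{Ka}, found characteristic spheres in a manifold with boundary that need at least two ordinary stabilizations. This is the best lower bound for such surfaces that we know of. (Lin and Mukherjee \cite{LMu} had obtained the same bound for systems of disks. For the different operation of adding handles to the surface, unbounded examples are due to Guth \cite{Gu} and Auckly \cite{Au}.)

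This paper shows that in the characteristic case there is no bound at all. We use the terminology of \cite{AKMR}. Manifolds and isotopies are smooth unless stated otherwise.

\begin{definition}
Two closed surfaces in the interior of a $4$-manifold $M$ are \emph{$n$-stably isotopic} if they are isotopic in $M\cs n\,\sss$. They are \emph{strictly} so if $n$ is the least such number.
\end{definition}

\begin{thm}\label{A}
For every $n\ge1$ there is a compact simply-connected $4$-manifold $M$ with connected boundary, containing homologous $2$-spheres $S_0,S_1$ of self-intersection $+1$ with simply-connected complements, that are topologically isotopic but not $n$-stably isotopic. For each $g\le n$, the same is true of the genus $g$ surfaces obtained from $S_0$ and $S_1$ by adding $g$ trivial handles.
\end{thm}

By \cite{AKMRS}, all of these pairs become isotopic after one sum with $S^2\widetilde\times S^2$. So the two $S^2$-bundles over $S^2$ can differ in effectiveness by an arbitrary amount. Theorem~\ref{A} also determines which stabilization numbers occur.

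\begin{cor}\label{B}
For all $n\ge1$ and $g\ge0$, some compact simply-connected $4$-manifold contains a pair of topologically isotopic genus $g$ surfaces with simply-connected complements that are strictly $n$-stably isotopic.
\end{cor}

As in \cite{AKMR}, the spheres are distinguished by blowing them down. Theorem~\ref{A} is thus closely tied to the following statement, in which ``rel $\partial$'' means ``by a diffeomorphism that is the identity on the boundary''.

\begin{thm}\label{C}
For every $n\ge1$ there are compact simply-connected spin $4$-manifolds $V_0,V_1$ with the same connected boundary, homeomorphic relative to that boundary, such that

\smallskip
{\bf a)} $V_0\cs\cp\cong V_1\cs\cp$ rel $\partial$, and

{\bf b)} $V_0\cs E_0\not\cong V_1\cs E_1$ rel $\partial$ whenever $E_0,E_1$ are closed simply-connected spin $4$-manifolds with signature zero and $b^+\le n$. In particular one may take $E_0=E_1=n\,\sss$.
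\end{thm}

\begin{remark}
Reversing orientations gives spheres of self-intersection $-1$. The boundary is essential to our argument, and we prove nothing about closed $4$-manifolds.
\end{remark}

\subsection*{\bf Twisted versus untwisted stabilization}
The difficulty in Theorem~\ref{C} is to have a) and b) at once. A pair satisfying b) alone might need many twisted stabilizations as well, and would then say nothing about a single sphere. We proceed in two steps.

First we find a rational homology sphere whose group $\hf$ has two generators that lie far, in degree, from each other and from all the rest (Section~\ref{S3}). Interchanging two copies of such a manifold changes the relative $\mathrm{Pin}(2)$ Bauer--Furuta invariant of a suitable $4$-manifold, and the change persists through many stabilizations (Section~\ref{S2}).

Then we construct a spin manifold $Z$ that acts as a catalyst (Section~\ref{S4}). Summing with any number of copies of $Z$ does no harm to the invariant. But once a single $\sss$ and a single $\cp$ are present, each copy of $Z$ gives up an $\sss$ summand. The theorems follow in Section~\ref{S5}.

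Several ideas are borrowed. The use of $\mathrm{Pin}(2)$ symmetry to survive a stabilization is due to J.~Lin \cite{Li}, and the use of $K$-theory Euler classes comes from Furuta \cite{Fu}. Permuting summands is a known source of corks \cite{DHM}. The calculation in Section~\ref{S3} is modeled on lattice homology \cite{Ne,OSS}, and the catalyst on the dissolving of elliptic surfaces \cite{Mo}.

\section{Some basic constructions}\label{S2}

Put $\bbf=\bz/2$. All Floer homology has $\bbf$ coefficients. The letter $Y$ denotes a rational homology $3$-sphere with a spin structure, which is omitted from the notation. A \emph{cobordism} is a compact connected spin $4$-manifold with $b_1=0$ whose ends are disjoint unions, possibly empty, of rational homology spheres.

\subsection*{\bf Floer spectra}
Let $G=\mathrm{Pin}(2)=S^1\cup jS^1$. Let $\bh$ be its quaternionic representation and $\rt$ the sign representation of $G/S^1$, and write $\alpha\colon S^0\to S^{\rt}$ for the inclusion. We use the following facts.

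\smallskip
(F1) There is a finite $G$-spectrum $\swf(Y)$ \cite{M1,M3}. Reversing orientation dualizes it, and disjoint unions go to smash products. There is an isomorphism of absolutely graded groups $H_*(\swf(Y);\bbf)\cong\hf_*(Y)$, by \cite{LM} together with \cite{KLT,CG,Ra}.

\smallskip
(F2) A cobordism $W$ induces a $G$-map
$$
\Psi_W\colon\swf(\partial_-W)\longrightarrow S^{\nu(W)}\wedge\swf(\partial_+W),\qquad \nu(W)=b^+(W)\,\rt+\tfrac{\sigma(W)}{16}\,\bh ,
$$
which is linear on $S^1$-fixed points \cite{M1,Kh,KLS}. Fractional suspensions are formal. On $\hf$ the degree shift is $\gr(W)=-b^+(W)-\sigma(W)/4$. The map depends only on $W$ rel $\partial$, up to automorphisms of $S^{\nu(W)}$ and of the individual boundary factors. Gluing along a boundary component gives composition, and connected sum gives smash product \cite{M2,KLS}. The gluing theorem is formulated in \cite{KLS} for $S^1$. For spin structures its constructions commute with $j$, and as usual we apply it $G$-equivariantly.

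\smallskip
(F3) In this category a $G$-map $S^0\to S^{b\rt}$ with $b\ge0$ is determined by its restriction to $S^1$-fixed points. Indeed all other orbits are free, and the free part of $S^{b\rt}$ has no equivariant homotopy below degree $b+1$. Hence a closed cobordism $E$ of signature zero has $\Psi_E=\alpha^{b^+(E)}$, up to a unit.

\subsection*{\bf Products and doubles}
The next fact is surely known to experts, and we believe it also appears in work of Sasahira and Stoffregen on the exact triangle. We include a proof.

\begin{lemma}\label{cyl}
The map $\Psi_{I\times Y}$ is an equivalence.
\end{lemma}

\begin{proof}
On the Coulomb slice of $Y$ the Seiberg--Witten vector field is $l+c$, where $l$ is linear and
$$c(b,\phi)=(\pi\tau(\phi),\ b\cdot\phi+\xi(\phi)\phi).$$
Here $\tau$ is the quadratic term, $\pi$ is projection to coclosed forms, and $\xi(\phi)$ is the function of mean zero with $d\xi(\phi)=(1-\pi)\tau(\phi)$.

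The map $\Psi$ is the finite-dimensional approximation of the Seiberg--Witten map on the double Coulomb slice, together with restriction to the boundary \cite{Kh}. Its construction uses only two things. The map is a Fredholm operator (with spectral boundary conditions) plus a compact map. Its zeros whose boundary values extend to bounded half-trajectories form a bounded set. As in \cite{M2,KLS}, a homotopy preserving these properties uniformly preserves $\Psi$. We make three such homotopies.

Write a $1$-form in the slice as $a=b(t)+\beta(t)dt$. Then $\beta(t)$ has mean zero, and $b(0),b(1)$ are coclosed. In the Dirac equation replace $a$ by
$$(1-s)a+s\big(\pi b+\xi(\phi)dt\big),\qquad 0\le s\le1.$$
Let $\eta(t)$ be the function of mean zero with $d_Y\eta=\pi b-b$. It vanishes for $t=0,1$. The exact part of the curvature equation says that $\pi b+\xi(\phi)dt=a+d\eta$. So multiplying $\phi$ by $e^{s\eta}$ identifies the zeros at parameter $s$ with the original ones. This fixes boundary values and preserves boundedness.

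At $s=1$ the component $a-\pi b$ has zero boundary value, and occurs only in the exact part of the curvature equation. On this component the linear operator is an isomorphism, since $b_1=b^+=0$. Scale the quadratic term of that equation to zero and split it off. What remains is the map $x\mapsto\dot x+(l+c)x$ on paths in the Coulomb slice of $Y$.

Let $V$ be the sum of the eigenspaces of $l$ with eigenvalues in $[-\mu,\mu]$, and let $p$ be the projection to $V$. Choose the approximating subspaces of the target to consist of paths in $V$. Their preimages also consist of paths in $V$, because the linear boundary value problem is invertible on the other eigenspaces. So for large $\mu$ it remains to approximate $F_1$, where
$$F_s(x)=\dot x+s(l+pc)x$$
acts on paths in $V$. A zero of $F_s$ in a fixed ball, whose ends extend to bounded half-trajectories, is a rescaled segment of a complete bounded trajectory of $l+pc$. For large $\mu$ these trajectories obey a priori bounds independent of the ball \cite[Proposition 3]{M1}. So we may deform to $s=0$.

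Now $F_0$ is a linear surjection with kernel $V$, and the boundary map on $V$ is the diagonal. If $N\subset V$ is an isolating block with entrance and exit sets $N_\pm$, then $\Psi$ is therefore a suspension of
$$S^V\longrightarrow N/\partial N\longrightarrow N/N_+\wedge N/N_-.$$
This is a Spanier--Whitehead duality, so the corresponding endomorphism of $\swf(Y)$ is an equivalence.
\end{proof}

\begin{lemma}\label{double}
Let $W\colon Y\to Y'$ be a cobordism consisting of one $2$-handle, and let $-W\colon Y'\to Y$ be its reverse. Then $\Psi_{-W}\circ\Psi_W=\alpha\wedge e$ for some self-equivalence $e$ of $\swf(Y)$.
\end{lemma}

\begin{proof}
The composite cobordism is obtained from $I\times Y$ by replacing a copy of $S^1\times D^3$ with $D^2\times S^2$. The common complement has $b_1=0$, so the gluing theorem of \cite{KLS} applies along $S^1\times S^2$. It expresses each invariant as the pairing of the type-A invariant of the complement with the type-R invariant of the filling.

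The unfolded spectrum of $S^1\times S^2$ is $S^0$. The type-R invariants of $S^1\times D^3$ and $D^2\times S^2$ are maps $S^0\to S^0$ and $S^0\to S^{\rt}$ respectively (see the first example in \cite[\S1]{KLS}), and are linear on $S^1$-fixed points. By (F3) they are $1$ and $\alpha$, up to units. Now apply Lemma~\ref{cyl}.
\end{proof}

\subsection*{\bf Isolated degrees}
Fix $\Delta\ge1$.

\begin{definition}
A degree $d$ is \emph{$\Delta$-isolated} for a finite $G$-spectrum $P$ if $H_d(P;\bbf)=\bbf$ and $H_{d'}(P;\bbf)=0$ for $0<|d'-d|\le\Delta$. A map $f\colon P\to P'$ is \emph{$\Delta$-sharp} at $d$ if $d$ is $\Delta$-isolated for both spectra and $f$ is an isomorphism on $H_d(\,\cdot\,;\bbf)$. We apply these terms to $Y$ and $W$ through $\swf(Y)$ and $\Psi_W$.
\end{definition}

Let $\Gamma=\langle j\rangle\cong\bz/4$. If $R$ is a connective commutative ring spectrum, we regard $R\wedge P$ as a local system of $R$-modules over $B\Gamma$. Postnikov truncation is functorial in this category. Every map from an object with homotopy in degrees $\ge d$ to one with homotopy in degrees $<d$ is zero.

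\begin{lemma}\label{sharp}
Let $W\colon Y\to Y'$ be a cobordism consisting of one $2$-handle. If $d$ is $\Delta$-isolated for $Y$ and $d+\gr(W)$ is $\Delta$-isolated for $Y'$, then $W$ is $\Delta$-sharp at $d$.
\end{lemma}

\begin{proof}
Smash the composite in Lemma~\ref{double} with $H\bbf$ and truncate to degrees $[d,d+1]$. The result is a pair of maps
$$\Sigma^dH\bbf\longrightarrow\Sigma^dH\bbf\longrightarrow\Sigma^{d+1}H\bbf$$
over $B\Gamma$. Their composite is $w_1(\rt)\ne0$ in $H^1(B\Gamma;\bbf)$. So the first map is nonzero in $H^0(B\Gamma;\bbf)$, which is the assertion.
\end{proof}

\subsection*{\bf The key nonvanishing result}

\begin{proposition}\label{swap}
Let $m\ge1$, $t\ge0$ and $\Delta=4m+2$. Suppose that $f\colon P\to P'$ is $\Delta$-sharp at two degrees $d_1<d_2$, and that $z\colon S^0\to Q$ is $\Delta$-sharp at $0$. Let $T$ be the transposition of $P'\wedge P'$. Then
$$
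\alpha^{2m}\wedge f\wedge f\wedge z^{\wedge t}\ \ne\ \alpha^{2m}\wedge\big(T\circ(f'\wedge f'')\big)\wedge z'
$$
for all $G$-maps $f',f''\colon P\to P'$ and $z'\colon S^0\to Q^{\wedge t}$.
\end{proposition}

\begin{proof}
Let $R=\tau_{\le2m}ku_{(2)}=ku_{(2)}/\beta^{m+1}$, where $\beta$ is the Bott class. We first check that $\alpha^{2m}$ is nonzero over $B\Gamma$ after smashing with $R$. We have
$$ku_{(2)}^*(B\Gamma)=\bz_{(2)}[\beta][[x]]/[4](x),$$
for the formal group law $x+y-\beta xy$. Under the Thom isomorphism $\alpha^2$ is the Euler class $[2](x)$ of $\rt\otimes\mathbb C$. The substitution $\beta\mapsto1$, $x\mapsto1-i$ defines a homomorphism to $\bz_2[i]$. It sends $[2](x)$ to $2$, and sends elements of degree $2q\ge0$ to multiples of $(1-i)^q$. If $\alpha^{2m}$ vanished in $R^{2m}(B\Gamma)$, it would be $\beta^{m+1}$ times an element of degree $4m+2$. Then $(1-i)^{2m+1}$ would divide $2^m$, which it does not.

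Next suppose $d$ is $\Delta$-isolated for a spectrum $X$, and set
$$X^{\ge d}=\tau_{\ge d}(R\wedge X),\qquad X^{\le d}=\tau_{\le d+2m}(R\wedge X),\qquad X^{d}=\tau_{[d,d+2m]}(R\wedge X).$$
Nonequivariantly and at $2$, the spectrum $X$ has one $d$-cell and no other cells within distance $\Delta$ of dimension $d$. Since $R$ has homotopy only in degrees $0,\dots,2m$, it follows that, as underlying $R$-modules:
\begin{itemize}
\item $X^d\simeq\Sigma^dR$;
\item the fiber of $X^{\ge d}\to X^d$ has homotopy in degrees $>d+\Delta$;
\item the cofiber of $X^d\to X^{\le d}$ is built from $R$-cells of dimension $<d-\Delta$.
\end{itemize}
A map that is $\Delta$-sharp at $d$ has odd degree on the $d$-cell, so it induces an equivalence of the objects $X^d$.

Smash the two maps in the statement with $R$. With tensor products over $R$, precompose and postcompose to obtain maps from
$$\mathcal S=P^{\ge d_1}\otimes P^{\ge d_2}\qquad\text{to}\qquad \mathcal T=S^{2m\rt}\wedge P'^{\,\le d_1}\otimes P'^{\,\le d_2}\otimes(Q^{\le0})^{\otimes t}.$$
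The right-hand map becomes zero. Indeed it has a tensor factor $P^{\ge d_2}\to P'^{\,\le d_1}$, and $d_2>d_1+\Delta$.

The left-hand map factors as $\mathcal S\to\mathcal S_0\to\mathcal T_0\to\mathcal T$, where $\mathcal S_0$ and $\mathcal T_0$ are formed from the objects $X^d$. The middle map is $\alpha^{2m}$ tensored with an equivalence of invertible objects, so it is nonzero. Put $D=d_1+d_2$. The cofiber of $\mathcal T_0\to\mathcal T$ has homotopy in degrees $<D+4m-\Delta$, so it receives no nonzero map from $\Sigma\mathcal S_0$. The cofiber of $\mathcal S\to\mathcal S_0$ has homotopy in degrees $>D+\Delta$, while $\mathcal T$ has homotopy in degrees $\le D+4m$. Hence both maps
$$[\mathcal S_0,\mathcal T_0]\to[\mathcal S_0,\mathcal T]\to[\mathcal S,\mathcal T]$$
are injective, and the left-hand map is nonzero.
\end{proof}

\section{Cobordisms that are sharp in two degrees}\label{S3}

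The goal of this section is the following result.

\begin{theorem}\label{twosharp}
For every $\Delta$ there is a simply-connected cobordism $W\colon Y\to Y'$ between rational homology spheres that is $\Delta$-sharp at two different degrees.
\end{theorem}

\subsection*{\bf The manifold $Y$}
Put $k=\Delta+2$, and write $\lambda=(x_1,\dots,x_k,y_1,\dots,y_{2k})$ for the coordinates on $\br^{3k}$. Let $\theta$ be a large integer, to be chosen later. Number the pairs $(i,j)$ by $\iota(i,j)=1,\dots,2k^2$, and set
$$A=100\cdot2^{2k^2}\theta,\qquad B=A+\theta,\qquad h_{ij}=\tfrac32A+2^{\iota(i,j)}\theta.$$
Consider the following list of linear forms $f_e(\lambda)$, each with an even integer $n_e$:
\begin{itemize}
\item each coordinate $\lambda_v$, listed three times, with $n_e=-2A,\ 2B,\ 2B$;
\item the forms $x_i+y_j$ and $x_i-y_j$, both with $n_e=2h_{ij}$.
\end{itemize}
Form a link $L$ with a $0$-framed unknot $U_v$ for each coordinate and an $n_e$-framed unknot $K_e$ for each form. The components bound disks that are disjoint, except that $K_e$ has one clasp with $U_v$ whenever $\lambda_v$ occurs in $f_e$. The sign of the clasp is the coefficient of $\lambda_v$. Any embedding of this pattern in $S^3$ will do. We fix one, so that only the framings depend on $\theta$.

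Let $Y$ be the result of surgery on $L$, and let $\Lambda$ be the linking matrix. The form $\sum f_e^2/n_e$ is positive definite, so $\Lambda$ is nondegenerate and $Y$ is a rational homology sphere.

\begin{proposition}\label{gap}
For large $\theta$, the manifold $Y$ has a spin structure with two $\Delta$-isolated degrees.
\end{proposition}

For $z=(\lambda,p)\in\bz^L$ define the \emph{weight}
$$w(z)=-\tfrac12z^T\Lambda z=-\sum_e\big(\tfrac12n_ep_e^2+p_ef_e(\lambda)\big).$$
Let $\wb(\lambda)$ be obtained by maximizing $w$ over the $p_e$ with $n_e>0$ and minimizing over the others. For any weight function, the weight of a unit lattice cube means the maximum over its vertices.

To compute $\wb$, put $\psi_h(u)=\max_{p\in\bz}(pu-hp^2)$. This equals $\max(0,|u|-h)$ for $|u|\le3h$, and always lies between $u^2/4h-h/4$ and $u^2/4h$. Then
$$\wb(\lambda)=\sum_v\varphi(\lambda_v)+\sum_{i,j}\big(\psi_{h_{ij}}(x_i+y_j)+\psi_{h_{ij}}(x_i-y_j)\big),\qquad\varphi=2\psi_B-\psi_A.$$
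The even function $\varphi$ vanishes on $[0,A]$, falls with slope $-1$ to $\varphi(B)=-\theta$, and rises with slope $1$ on $[B,3A]$. Beyond $3A$ it exceeds $A$.

Let $\ck$ be the complex of cubes $\tau$ of $\bz^{3k}$ with $\wb(\tau)<\theta$. At a vertex of $\ck$, each term of $\wb$ is less than $(3k+1)\theta$. So throughout $\ck$ we have
\begin{equation}\label{box}
|\lambda_v|\le1.1A,\qquad|x_i|+|y_j|\le1.6A,
\end{equation}
and consequently
\begin{equation}\label{wbar}
\wb(\lambda)=\sum_v\varphi(\lambda_v)+\sum_{i,j}\max(0,\,|x_i|+|y_j|-h_{ij}).
\end{equation}
Write $\gr_s\ck$ for the cubical chain complex over $\bbf$ of the pair $(\{\wb\le s\},\{\wb<s\})$ in $\ck$.

\begin{lemma}\label{level}
The homology of $\gr_0\ck$ has rank three, with generators in dimensions $1$, $k$ and $2k$. For all other $s>-\theta$, the complex $\gr_s\ck$ is acyclic.
\end{lemma}

\begin{proof}
Let $\ck_x\subset\ck$ be the subcomplex where all $|y_j|\le A$, and $\ck_y$ the subcomplex where all $|x_i|\le A$. By \eqref{box}, $\ck=\ck_x\cup\ck_y$. By \eqref{wbar}, $\wb$ is nondecreasing in each $|y_j|$ on $\ck_x$. So $\ck_x$ collapses onto $\{y=0\}$ without raising weights, and there $\wb=\sum\varphi(x_i)$.

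The chain complex of $[-3A,3A]$, filtered by $\varphi$, is filtered homotopy equivalent to that of one edge of weight $0$ with two endpoints of weight $-\theta$. Taking the $k$-th tensor power, we see that in the range $s>-\theta$ the complexes $\gr_s\ck_x$ have just one homology class. It has $s=0$ and dimension $k$. In the same way $\ck_y$ has one class, with $s=0$ and dimension $2k$. Finally $\ck_x\cap\ck_y$ collapses to the origin, which has weight $0$. The Mayer--Vietoris sequence gives the result.
\end{proof}

\subsection*{\bf The surgery complex}
We use the link surgery formula of Manolescu and Ozsv\'ath \cite[Theorem 1.1]{MO}. Its factors are indexed by pairs $(M,\mathbf s)$, where $M$ is a sublink. We index them instead by the unit cubes $\sigma$ of $\bz^L$. The cube has edge directions $L_\sigma=L-M$, and its center $z$ is given by $\Lambda z=\mathbf s-\frac12\sum_{i\in M}\Lambda_i$. Put $t_i=(\Lambda z)_i$. In these terms the formula says the following.

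\smallskip
(S1) For a self-conjugate spin$^c$ structure on $Y$, the completed complex $\mathit{CF}^-$ is equivalent to $\prod_\sigma\mathfrak A_\sigma$ as a relatively graded complex. Here $\mathfrak A_\sigma$ is the generalized Floer complex of the sublink $L_\sigma$ in multigrading $(t_i)_{i\in L_\sigma}$. The differential maps $\mathfrak A_\sigma$ to the factors belonging to $\sigma$ and its faces. Setting one variable $U$ to zero gives a complex $\widehat C=\prod\widehat{\mathfrak A}_\sigma$ computing $\hf$. We fix a spin structure inducing this spin$^c$ structure.

\smallskip
(S2) At a vertex $z$, the homology of $\mathfrak A_z$ is $\bbf[[U]]$, generated in degree $d_0-2w(z)$ for a constant $d_0$. The map from a cube to any of its facets becomes an isomorphism on homology when $U$ is inverted.

\smallskip
(S3) There is a constant $b$, independent of the framings, with the following property \cite[\S10]{MO}. Call a direction $i\in L_\sigma$ \emph{steep} if $|t_i|>b$. Then $w$ is monotone in direction $i$ on $\sigma$, and the map to the corresponding facet of larger weight is a quasi-isomorphism.

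\smallskip
Call $\sigma$ \emph{good} if the clasp graph of $L_\sigma$ becomes a forest when its steep components $K_e$ are deleted. The second part of the next lemma is essentially in \cite{OSS}.

\begin{lemma}\label{stalk}
{\bf a)} There is a constant $C$, independent of $\theta$, such that the homology of every $\widehat{\mathfrak A}_\sigma$ lies in degrees $\le d_0-2w(\sigma)+C$.

{\bf b)} If $\sigma$ is good, then $H(\mathfrak A_\sigma)\cong\bbf[[U]]$, generated in degree $d_0+\dim\sigma-2w(\sigma)$.
\end{lemma}

\begin{proof}
Passing to a facet as in (S3) does not change the weight. Repeating this until no direction is steep leaves one of finitely many complexes, which proves a).

For b), first remove the steep $K_e$. The $K_e$ are mutually unlinked, so removing one does not affect the steepness of the others. We are left with a forest.

A leaf $i$ of the forest is a meridian of its neighbor. So $t_i\in\frac12+\bz$, and link Floer homology is supported where the $i$-th Alexander grading is $\pm\frac12$. Hence the positive facet map is a quasi-isomorphism for $t_i\ge\frac12$, and the negative one is for $t_i\le-\frac12$. The increments of $w$ along the edges of $\sigma$ in direction $i$ are $-t_i\pm\frac12$, so the facet in question has the same weight as $\sigma$. The same conclusion holds for a split unknot, where $t_i\in\bz$ and the increments are $-t_i$. By induction we reach a vertex, and (S2) applies.
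\end{proof}

\subsection*{\bf Proof of Proposition~\ref{gap}}
For a cube $\tau$ of $\bz^{3k}$, let $\widehat C_\tau$ be the subquotient of $\widehat C$ formed by the cubes lying over $\tau$. Let $\widehat C_\ck$ be the subcomplex lying over $\ck$. We take $\theta$ large compared with $k$, $b$ and $C$.

\smallskip
\emph{Step 1: only $\widehat C_\ck$ matters.} Let $\lambda$ be the center of $\tau$. Over $\tau$ we have $t_e=n_ep_e+f_e(\lambda)$. Let $\varepsilon_e$ be an edge of the $p_e$-line whose midpoint is closest to $-f_e(\lambda)/n_e$. Every other edge has $|t_e|\ge|n_e|/2$, so it is steep and cancels against its endpoint of larger weight. This is the usual truncation \cite[\S10]{MO}. It leaves the open edge $\varepsilon_e$ if $n_e>0$, and the closed edge if $n_e<0$.

When $n_e>0$, the edge $\varepsilon_e$ contains a maximizing value of $p_e$ for each vertex of $\tau$. So every surviving cube has weight at least $\wb(\tau)$. By Lemma~\ref{stalk}a), $H(\widehat C_\tau)$ lies in degrees $\le d_0-2\wb(\tau)+C$. Filtering by $\dim\tau$, we find that $H(\widehat C/\widehat C_\ck)$ lies in degrees $\le d_0-2\theta+C$.

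\smallskip
\emph{Step 2: every cube over $\ck$ is good.} Suppose that $f_e=x_i\pm y_j$, and that $K_e$ is a direction of $\sigma$ that is not steep. At the center of $\sigma$, the number $f_e(\lambda)$ is within $b$ of an odd multiple of $h_{ij}$. By \eqref{box} this forces
$$|f_e(\lambda)|=|x_i|+|y_j|\qquad\text{and}\qquad\big||x_i|+|y_j|-h_{ij}\big|\le b.$$
It also shows that this happens for at most one of the two signs.

A cycle in the clasp graph would therefore give a cycle, of length at most $3k$, in the complete bipartite graph on the $x_i$ and $y_j$. Around it, the alternating sum of the numbers $|x_i|+|y_j|$ is zero. But the alternating sum of the $h_{ij}$ is a nonzero multiple of $\theta$. This is impossible once $\theta>3kb$.

\smallskip
\emph{Step 3: the weight filtration.} By Lemma~\ref{stalk}b) and homological perturbation, we may replace $\widehat C_\ck$ by a complex with one generator for each cube $\sigma$ over $\ck$, of degree $d_0+\dim\sigma-2w(\sigma)$. The differential still maps cubes to faces, so it does not raise the weight. By degree, its weight-preserving part involves only facets. By (S2), it is the sum of all facets of the same weight. Thus the associated graded complex consists of the locally finite cubical chains of $\ck\times\br^{\{e\}}$, graded by $w$. Only finitely many weights occur in each degree, so the spectral sequence converges.

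We now eliminate the variables $p_e$. Let $N_+$ be the number of positive $n_e$, and let $w^+$ be the maximum of $w$ over the corresponding variables. Product with the locally finite fundamental class of $\br^{N_+}$ is a filtered chain map from the complex weighted by $w^+$ to the complex weighted by $w$. It is a quasi-isomorphism on associated graded complexes. Indeed, over any one cube of the source, the cancellation in Step 1 pairs cubes of equal weight. It leaves only $\prod\varepsilon_e$, whose weight is $w^+$.

The remaining variables have $n_e<0$, and for these $f_e$ is a single coordinate. It takes at most two consecutive values on the vertices of $\tau$. Hence one integer $p_e$ minimizes the weight at all vertices of $\tau$ at once, and $w^+$ is monotone on either side of it. The fiber over $\tau$ collapses to this point, which has weight $\wb(\tau)$. So projection to $\ck$ is also a quasi-isomorphism on associated graded complexes.

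The first page is therefore $\bigoplus_sH(\gr_s\ck)$, where a class of dimension $i$ and weight $s$ has degree $d_0+N_++i-2s$. By Lemma~\ref{level} it has three classes in degrees
$$d_0+N_++1,\qquad d_0+N_++k,\qquad d_0+N_++2k,$$
and all others have degree at least $d_0+2\theta$. No differential can involve these three classes. By Step 1 they are the only classes of $\hf(Y)$ within distance $\theta$ of $d_0$. Since $k=\Delta+2$, their degrees are $\Delta$-isolated. \qed

\subsection*{\bf Proof of Theorem~\ref{twosharp}}
Let $\gamma$ be a knot in a spin rational homology sphere $Y_0$. Attach a $2$-handle along $\gamma$ with a very negative framing, of the parity for which the spin structure extends. The resulting cobordism $Y_0\to Y_1$ is negative definite, so it has $\gr=1/4$.

The large surgery theorem for rationally null-homologous knots (\cite[\S\S4, 6]{OS2}, and \cite{Rx} for negative framings) identifies its cobordism map on $\hf$, in a spin$^c$ structure $\mathfrak t$, with the natural map
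$$C\{i=0\}\longrightarrow C\{\min(i,j-s)=0\}.$$
Here $C$ is the knot Floer complex. Up to a constant, $2s=\langle c_1(\mathfrak t),F\rangle+F\cdot F$, where $F$ is the rational homology class containing the core of the handle. For the spin structure, $s\to-\infty$ with the framing, and so the map is eventually an isomorphism. Thus $\hf_{d+1/4}(Y_1)\cong\hf_d(Y_0)$ for all $d$. By Lemma~\ref{sharp}, the handle is $\Delta$-sharp at every $\Delta$-isolated degree.

Now take $Y$ from Proposition~\ref{gap}. Attach such handles one after another, along disjoint knots representing generators of $\pi_1(Y)$. The composite $W$ is simply-connected, and it is $\Delta$-sharp at two degrees by (F2). \qed

\section{Catalysts}\label{S4}

\begin{theorem}\label{cat}
For every $\Delta$ there is a simply-connected spin $4$-manifold $Z$, bounded by a rational homology sphere, such that

\smallskip
{\bf a)} $Z\colon\emptyset\to\partial Z$ is $\Delta$-sharp at $0$, and

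{\bf b)} $Z\cs2\,\cp\cong Z'\cs3\,\cp\cs q\,\cpb$ for some manifold $Z'$ and some $q\ge1$.
\end{theorem}

\subsection*{\bf The plumbing $Z$}
For $a\ge2$ let $D_a$ be the disk bundle over $S^2$ with Euler number $a$. Let $P_a$ be the linear plumbing of $a-1$ spheres of square $-2$. Blowing up $a-1$ times and blowing down once gives
\begin{equation}\label{trade}
D_a\cs(a-1)\,\cpb\ \cong\ P_a\cs\cp ,
\end{equation}
and identifies $\partial D_a$ with $\partial P_a$. To \emph{trade} a sphere of square $a$ is to replace its neighborhood by $P_a$. By \eqref{trade}, undoing a trade uses up one $\cp$ summand and produces $a-1$ summands $\cpb$. Redoing it has the opposite effect.

Choose $r$ with $r(r+1)-2\ge\Delta$, and put $\ell=2r+1$ and $N=2\ell+1$. Start with the trace of a $+1$-framed unknot $J$ and $\ell$ parallel meridians $K_1,\dots,K_\ell$, each framed $N$. Let $Z$ be the result of trading the $\ell$ spheres given by the $K_i$. Then $Z$ is the star-shaped plumbing with central weight $1-\ell=-2r$ and $\ell$ legs $P_N$. It is simply-connected and spin, with $b^+=1$ and $b^-=\ell(N-1)$. Thus
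$$\gr(Z)=\big(\ell(N-1)-5\big)/4.$$

\subsection*{\bf Proof of Theorem~\ref{cat}a)}
Build $Z$ from $B^4$ by attaching the legs one handle at a time, and the central handle last. Until the last step, the boundary is a connected sum of lens spaces whose correction term is $b_2/4=\gr$ \cite{OS1}. By Lemma~\ref{sharp}, it is enough to show that $\gr(Z)$ is $\Delta$-isolated for $\partial Z$.

The manifold $-\partial Z$ bounds the negative definite plumbing with central weight $-1$ and $\ell$ leaves of weight $-N$. The complement of the $\ell$ leaf spheres has first homology of odd order, and so a unique spin structure. It follows that the spin structure on $\partial Z$ is the one given by the characteristic vector $\kappa$ dual to the sum of the leaves. Note that $\kappa^2=-\ell N$.

This plumbing has one bad vertex. So $\mathit{HF}^+(\partial Z)$ is computed from the connected components of the sublevel sets of $\chi(v)=-(\kappa(v)+v\cdot v)/2$ on its lattice \cite{OS1,Ne}. If $u$ is the central coordinate, then
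$$2\chi=u^2-\ell u+\sum_{i=1}^\ell\big(Np_i(p_i+1)-2up_i\big).$$
For fixed $u$ this is a sum of convex functions of the $p_i$, and consecutive values of $u$ have a common minimizer. So the components are those of the sublevel sets of $\min_p\chi$. This function of $u$ equals $(u^2-\ell|u|)/2$ for $|u|\le N$, and increases with $|u|$ beyond that. Hence there are two components, which appear at level $-\mu=-r(r+1)/2$ and merge at level $0$.

Therefore $\mathit{HF}^+(\partial Z)$ is the sum of an infinite tower and $\bbf[U]/U^{\mu}$. Both have their lowest element in degree
$$d=-(\kappa^2+\ell+1)/4-2\mu .$$
So $\hf(\partial Z)$ has two generators in degree $d$, and one more in degree $d+2\mu-1=\gr(Z)$. The last degree is $\Delta$-isolated because $2\mu-2\ge\Delta$. \qed

\subsection*{\bf Proof of Theorem~\ref{cat}b)}
We free $J$ from $K_1,\dots,K_\ell$, one strand at a time. At the start of stage $i$, the situation is as follows. The $K$'s form an unlink, and all their spheres are traded. There are two spare $\cp$ summands. The $+1$-framed circle $J$ bounds a disk meeting each of $K_i,\dots,K_\ell$ once and missing all other attaching circles.

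Undo the trade on $K_i$, using the first $\cp$, and slide $K_i$ over $J$. This removes $K_i$ from the disk and lowers its framing by one. It also wraps $K_i$ once around the strands $K_{i+1},\dots,K_\ell$.

For each $j>i$ in turn, make three moves. First undo the trade on $K_j$, using the second $\cp$. Then use one $\cpb$ to change a crossing of $K_i$ with $K_j$, away from the disk of $J$, so as to unwrap them. This adds a $-1$-framed circle and lowers both framings by one. Finally trade $K_j$ again. The three moves together do not change the number of spare summands of either sign, since the framing of $K_j$ has dropped by one. They do not affect the spheres of the other $K$'s.

Now $K_i$ is isotopic, in the complement of the other $K$'s, to its original position. So it again gives a sphere disjoint from theirs, and we trade it. Its framing has dropped by $\ell-i+1$ during this stage. We therefore recover the first $\cp$, with $\ell-i+1$ copies of $\cpb$ left over. All framings stay at least $N-\ell\ge2$, so every trade is defined.

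After stage $\ell$, the circle $J$ is split from the rest of the diagram and contributes a third $\cp$. This proves b), with $q=\ell(\ell+1)/2$. \qed

\section{The proofs of Theorems \ref{A} and \ref{C}}\label{S5}

Fix $n\ge1$, and put $m=n$ and $\Delta=4m+2$. Take $W\colon Y\to Y'$ from Theorem~\ref{twosharp} and $Z$ from Theorem~\ref{cat}. We first work with disconnected boundaries. All connected sums are interior.

\subsection*{\bf The manifolds and the spheres}
Let $X_0=W\cs W$, a cobordism from $Y\sqcup Y$ to $Y'\sqcup Y'$. Let $X_1$ be the same manifold with the labels of the two copies of $Y'$ interchanged. These are simply-connected spin manifolds with the same Euler characteristic and the same spin boundary. The union $X_0\cup-X_1$ has signature zero, so it is a spin boundary. By Kreck \cite[Theorem 2]{Kr}, for some $t\ge2$ there is a diffeomorphism
$$\psi\colon X_0\cs t\,\sss\longrightarrow X_1\cs t\,\sss\qquad\text{rel }\partial.$$
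We have no control over $t$, and will need none. Set
$$H=tZ\cs\sss,\qquad \widetilde V_i=X_i\cs H .$$
Recall that $\sss\cs\cp\cong2\,\cp\cs\cpb$. Using this, and applying Theorem~\ref{cat}b) $t$ times, we get
$$H\cs\cp\ \cong\ tZ'\cs(t+2)\,\cp\cs(tq+1)\,\cpb\ \cong\ H'\cs t\,\sss$$
for some $H'$. Fix this identification. Then $\psi\cs\mathrm{id}_{H'}$ is a diffeomorphism
$$\Phi\colon\widetilde V_0\cs\cp\longrightarrow\widetilde V_1\cs\cp\qquad\text{rel }\partial.$$

We can arrange that $\Phi$ preserves the class $h$ of the line in $\cp$. Write $h=h'+cu$, with $h'\in H_2(H')$, $c\in\bz$ and $u\in H_2(t\,\sss)$ primitive. The vectors $u$ and $\psi_*u$ lie in the even lattice $H_2(X_1\cs t\,\sss)$, which contains two hyperbolic summands. They have the same square, and each pairs to $1$ with some vector. By Eichler's criterion \cite[Proposition 3.3]{GHS}, they are related by a product of transvections based at one hyperbolic summand. Wall \cite{W2} realizes these transvections by diffeomorphisms supported in the interior. After composing $\psi$ with them, we have $\psi_*u=u$ and so $\Phi_*h=h$.

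In $\widetilde M=\widetilde V_0\cs\cp$, let $S_0$ be the line, and let $S_1$ be the preimage of the line under $\Phi$. These are homologous spheres of square $+1$. Choose disjoint arcs, missing both spheres, that join the boundary components of $\widetilde M$ in a tree. Remove their neighborhoods to obtain $M$. This changes neither $\pi_1$ nor $H_2$, and $\partial M$ is a connected rational homology sphere.

Let $V_i$ be the result of blowing down $S_i$ in $M$. It is $\widetilde V_i$ with the same arcs removed. In particular $V_i$ is spin and simply-connected, and so $M-S_i$ is simply-connected.

\subsection*{\bf Proof of Theorem~\ref{C}}
Part a) holds because both sides are $M$.

Both $H_2(V_0)$ and $H_2(V_1)$ are identified with $h^\perp\subset H_2(M)$, compatibly with the identity of the boundary. For simply-connected smooth manifolds bounded by a rational homology sphere, any such isometry is induced by a homeomorphism extending the boundary identification \cite[0.7 and 0.8]{Bo}. Thus $V_0$ and $V_1$ are homeomorphic relative to the boundary.

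For b), suppose that $V_0\cs E_0\cong V_1\cs E_1$ rel $\partial$. Then $b^+(E_0)=b^+(E_1)$, and after further stabilization we may assume that both equal $2m-1$. Filling in the arcs gives $\widetilde V_0\cs E_0\cong\widetilde V_1\cs E_1$ rel $\partial$. By (F2) and (F3), the invariants of these two manifolds are
$$\alpha^{2m}\wedge\Psi_W\wedge\Psi_W\wedge\Psi_Z^{\wedge t}\qquad\text{and}\qquad\alpha^{2m}\wedge\big(T\circ(\Psi_W\wedge\Psi_W)\big)\wedge\Psi_Z^{\wedge t}.$$
They must agree up to a unit and automorphisms of the individual factors. But $\Psi_W$ is $\Delta$-sharp at two degrees, and $\Psi_Z$ is $\Delta$-sharp at $0$. This contradicts Proposition~\ref{swap}, where the automorphisms are absorbed into $f'$, $f''$ and $z'$. \qed

\subsection*{\bf Proof of Theorem~\ref{A}}
Carry out the construction above with $3n$ in place of $n$. For $0\le g\le n$, let $F_i$ be obtained by adding $g$ trivial handles to $S_i$ inside a tubular neighborhood. Its complement is still simply-connected.

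Blow up the homeomorphism $V_0\to V_1$ found above. This gives a homeomorphism of $M$ that fixes $\partial M$, acts trivially on $H_2(M)$, and carries a tubular neighborhood of $S_0$ to one of $S_1$ by a bundle map. We may assume that it carries $F_0$ to $F_1$. Since $\partial M$ is a connected rational homology sphere, such a homeomorphism is topologically isotopic to the identity, by Orson and Powell \cite{OP}. So $F_0$ and $F_1$ are topologically isotopic.

Let $N_g$ be the exterior in $\cp$ of a line with $g$ trivial handles added. It is simply-connected and spin, with Euler characteristic $2g+1$. The exterior of $F_i$ in $M$ is $V_i\cs N_g$. If $F_0$ and $F_1$ were $n$-stably isotopic, isotopy extension would give a diffeomorphism
$$V_0\cs N_g\cs n\,\sss\ \longrightarrow\ V_1\cs N_g\cs n\,\sss$$
that is the identity on $\partial M$. Let $\rho$ be its restriction to $\partial N_g$. Glue $-N_g$ to the left side by the identity and to the right side by $\rho$. This gives $V_0\cs E_0\cong V_1\cs E_1$ rel $\partial$, where
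$$E_0=(N_g\cup-N_g)\cs n\,\sss,\qquad E_1=(N_g\cup_\rho-N_g)\cs n\,\sss .$$
Both are closed and simply-connected, with signature zero and $b^+=2g+n\le3n$. The first is spin, and hence so is the second. This contradicts Theorem~\ref{C}b). \qed

\subsection*{\bf Proof of Corollary~\ref{B}}
Apply Theorem~\ref{A} with $\max(n,g)$ in place of $n$. The resulting genus $g$ surfaces are topologically isotopic in a simply-connected manifold $M$. By \cite{Ga} or \cite[Theorem A]{GOP}, they are strictly $n'$-stably isotopic for some finite $n'$, and necessarily $n'>n$. They are therefore strictly $n$-stably isotopic in $M\cs(n'-n)\,\sss$. \qed

\end{document}
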